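\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\C\mathrm P}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\g}{\mathfrak g}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Om}{\Omega}
\newcommand{\Up}{\Upsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}
\title{Parabolic geometries on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kobayashi and Ochiai listed the compact K\"ahler--Einstein manifolds with a
holomorphic conformal, Grassmannian, spinorial or similar structure. We prove
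that, for models of rank at least two and in every dimension, their list stays
complete when the Einstein condition is replaced by flatness of the structure,
or by semi-ampleness of the canonical bundle. Together with work of Jahnke and
Radloff, this classifies the projective manifolds locally modelled on a flag
variety of a simple group. The proof treats a family of tori as a geometry
which has to be included in the parabolic one. Its Kodaira--Spencer map then
becomes a Lie algebra cocycle, and Kostant's theorem forces it to vanish. For
curved structures of rank at least two on projective manifolds, the
classification is reduced to the abundance conjecture.
\end{abstract}

\maketitle

\section{Introduction}

We start from two constructions of compact complex manifolds which look
locally like a flag variety $X=G/P$. All manifolds in this paper are connected
and all geometric structures are holomorphic.

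\begin{ex}[Kobayashi--Ochiai \cite{KO1,KO2}]\label{ex:KO}
Let $X$ be an irreducible compact Hermitian symmetric space of rank at least
two, and let $G_0$ be its complex linear isotropy group. The $G_0$--structures
are conformal structures if $X$ is a quadric, Grassmannian structures if $X$
is a Grassmannian, and spinorial structures if $X$ is a spinor variety. Flat
ones exist on $X$, on tori, and on the compact quotients of the dual bounded
symmetric domain $\D\subset X$. Kobayashi and Ochiai proved that a compact
K\"ahler--Einstein manifold with a $G_0$--structure is $X$, a finite \'etale
quotient of a torus, or a quotient of $\D$, according as the Einstein constant
is positive, zero or negative.
\end{ex}

\begin{ex}[Jahnke--Radloff \cite{JR1,JR3}]\label{ex:JR}
Let $\tau$ lie in the upper half plane and let $z\in\C^2$. An order in an
indefinite rational quaternion division algebra yields a discrete group of
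projective transformations
\[
(\tau,z)\mapsto
\Bigl(\frac{a\tau+b}{c\tau+d},\ \frac{z+m+\tau n}{c\tau+d}\Bigr).
\]
The quotient is a Kuga fibre space, a family of abelian surfaces over a compact
Shimura curve. It is locally modelled on $\CP^3$ and has no K\"ahler--Einstein
metric. Jahnke and Radloff showed that a projective manifold locally modelled
on a projective space is that space, a finite \'etale quotient of an abelian
variety, a ball quotient or, up to a finite \'etale cover, one of an explicit
class of Kuga fibre spaces over Shimura curves.
\end{ex}

Each of these manifolds is a quotient of an open orbit of a subgroup of $G$.
In the second example the subgroup is neither reductive nor solvable, and this
produces an intermediate Kodaira dimension. So one asks: \emph{Do models other
than the projective space have such examples? Which compact K\"ahler manifolds
are locally modelled on a given flag variety?}

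Several cases are known. Manifolds with rational curves were treated by Ye
\cite{Ye}, by Hwang and Mok \cite{HM}, and by Biswas and McKay \cite{BM1}.
McKay \cite{McK} proved rigidity for many geometries defined by
distributions. Jahnke and Radloff \cite{JR2} showed that projective threefolds
with a conformal structure belong to the list of Example~\ref{ex:KO}. Biswas
and McKay \cite{BM2} studied flat geometries on projective manifolds through
the subvarieties which develop to the model. To our knowledge, the question has
remained open for all models of Example~\ref{ex:KO} of dimension at least four.

We prove that these models have no further flat examples. Curved structures
give nothing new either, as long as the canonical bundle is semi-ample. We do
not remove this last hypothesis; for projective manifolds without rational
curves it is what the abundance conjecture predicts. As a consequence, we
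classify the projective manifolds locally modelled on any flag variety of a
simple group, with no further hypothesis.

The approach resembles that of Doubrov and Slov\'ak \cite{DS}. They compare two
geometries on one manifold through an inclusion of the models, and use
Kostant's cohomology to control the result. Here the smaller geometry is that
of a family of tori. Its inclusion into a parabolic geometry produces a
cochain, and the K\"ahler condition makes this cochain closed.

Section~\ref{sec:2} collects the background. The classification is stated in
Theorems~\ref{t:main} and~\ref{t:flag}. Two computations follow, one for
families of tori (Theorem~\ref{t:tori}) and one for the Atiyah class
(Theorem~\ref{t:atiyah}). The last section combines them and ends with an
example showing the role of the K\"ahler condition.

\section{Holomorphic parabolic geometries}\label{sec:2}

Our reference for this section is \cite{CS}. Let $G$ be a complex simple group
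of adjoint type. A parabolic subgroup $P$ corresponds to a grading
$\g=\g_{-k}\oplus\dots\oplus\g_k$, with $\pp=\g_0\oplus\pp_+$ and
$\pp_+=\g_1\oplus\dots\oplus\g_k$. We write $\langle\ ,\ \rangle$ for the
Killing form. A \emph{parabolic geometry} of type $(G,P)$ on $M$ is a
holomorphic principal $P$--bundle $\G\to M$ with a holomorphic Cartan
connection. It gives $TM=\G\times_P\g/\pp$ and $\Om^1_M=\G\times_P\pp_+$.

A geometry with zero curvature is called \emph{flat}. It amounts to an atlas
with values in $X=G/P$ and transition maps in $G$, so it has a monodromy
representation $\pi_1(M)\to G$ and a developing map. Flat geometries are
\emph{regular}. The only property of regular geometries that we need is that
the subbundle $T^{-1}M$ defined by $\g_{-1}$ is bracket generating.

If $P\subset P'$ and $\G\to M'$ is a geometry of type $(G,P')$, then the same
Cartan connection is a geometry of type $(G,P)$ on the \emph{correspondence
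space} $\G/P$. This is a bundle over $M'$ with fibre $P'/P$.

\begin{thm}[Biswas--McKay \cite{BM1}]\label{t:BM}
A compact K\"ahler manifold with a parabolic geometry of type $(G,P)$ is the
correspondence space of a geometry of some type $(G,P')$, with
$P\subset P'\subset G$, on a compact K\"ahler manifold without rational
curves.
\end{thm}

The case $P'=G$ means that the manifold is $X$ with its flat geometry.

Assume now that $k=1$, and put $V=\g_{-1}$, so that $V^*=\g_1$. The Levi
subgroup $G_0$ is a reductive subgroup of $GL(V)$ containing the scalars. If
$E$ is the grading element, then $\langle E,A\rangle=-2\tr(\ad A|_V)$ for
$A\in\g_0$. Hence
\begin{equation}\label{trace}
\tr\bigl(\ad[\xi,u]|_V\bigr)=-\tfrac12\langle\xi,u\rangle,
\qquad \xi\in\g_1,\ u\in\g_{-1}.
\end{equation}
Locally there are holomorphic \emph{Weyl connections} on $TM$. They form an
affine space over the holomorphic one--forms, and a form $\Up$ changes the
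derivative in the direction $u$ by the action of $-[\Up,u]\in\g_0$.

We say that $X$ has \emph{higher rank} if $k=1$ and $X$ is not a projective
space. These are the models of Example~\ref{ex:KO}. For them, Kostant's theorem
shows that $H^1(\g_{-1},\g)$ vanishes in positive homogeneities, see
\cite{Yam} or \cite[Section~4.3]{CS}. Consequently, $G_0$--structures are
equivalent to normal parabolic geometries. The opposite grading has higher
rank as well, and for it the vanishing says:
\begin{equation}\label{kostant}
\begin{gathered}
\text{if $N\colon\g_1\to\g_0$ is linear and $[N_\xi,\xi']=[N_{\xi'},\xi]$ for all $\xi,\xi'$,}\\
\text{then there is $u\in\g_{-1}$ such that $N_\xi=[\xi,u]$ for all $\xi$.}
\end{gathered}
\end{equation}

We need two more facts about $G_0$--structures of higher rank. First,
$GL(V)/G_0$ is an affine variety, so it is an orbit in a rational
representation $W$ of $GL(V)$. We let the orbit span $W$, so that the scalars
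act trivially. A $G_0$--structure is then a holomorphic section $s$ of the
tensor bundle associated with $W$.

Second, the germs of infinitesimal automorphisms form a local system on $M$.
Indeed, they are the parallel sections of a holomorphic connection on
$\G\times_P\g$, see \cite[Section~1.5]{CS}. A parallel germ at a point of a
coordinate ball extends to the ball by radial parallel transport, and the
extension is parallel by the identity theorem.

\section{Inclusions and the classification}\label{sec:3}

Let $G\to\tilde G$ be a homomorphism which maps $P$ into $\tilde P$ and induces
an isomorphism $\g/\pp\to\tilde\g/\tilde\pp$. Extension of the structure group
turns each geometry of type $(G,P)$ into one of type $(\tilde G,\tilde P)$ on
the same manifold. Using Onishchik's theorem \cite{On}, Doubrov and Slov\'ak
\cite{DS} showed that there are three kinds of proper inclusions between
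parabolic geometries of simple groups. They are given by $C_l\subset A_{2l-1}$
on $\CP^{2l-1}$, by $G_2\subset B_3$ on the five--dimensional quadric, and by
$B_l\subset D_{l+1}$ on the spinor variety. In all three, the larger geometry
has $k=1$.

The last inclusion rests on the decomposition
$\Lambda^2\C^{l+1}=\Lambda^2\C^l\oplus\C^l$. Accordingly, write a point of the
big cell of the spinor variety as a skew matrix
$\left(\begin{smallmatrix}Y&z\\-z^t&0\end{smallmatrix}\right)$. Congruence by
$\left(\begin{smallmatrix}1&0\\n^t&1\end{smallmatrix}\right)\in GL(l+1,\C)$,
followed by a translation, gives the automorphisms
\begin{equation}\label{skew}
(Y,z)\mapsto(Y,\ z+m+Yn),\qquad m,n\in\C^l,
\end{equation}
of the flat spinorial structure. They have the same shape as the lattice
translations in Example~\ref{ex:JR}, so one might expect spinorial Kuga fibre
spaces. Our main result rules these out, along with their analogues for all
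other models of higher rank.

\begin{thm}\label{t:main}
Let $X$ have higher rank and let $M$ be a compact K\"ahler manifold with a
holomorphic $G_0$--structure. The following conditions are equivalent.
\begin{enumerate}
\item The structure is flat.
\item $M$ contains a rational curve, or $K_M$ is semi-ample.
\item $M$ is $X$, a finite \'etale quotient of a torus, or a quotient of the
bounded symmetric domain dual to $X$.
\end{enumerate}
\end{thm}

The proof is given in Section~\ref{sec:6}. Let us first derive the
classification for all flag varieties of simple groups. The use of Demailly's
integrability theorem in this context is due to McKay \cite{McK}.

\begin{thm}\label{t:flag}
Let $M$ be a projective manifold with a regular parabolic geometry of type
$(G,P)$. Then either $M=G/P$ with its flat geometry, or $M$ is a correspondence
space over a projective manifold $M'$ without rational curves, whose type
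$(G,P')$ is $|1|$--graded. If the geometry is flat, then $M'$ is
\begin{enumerate}
\item[(a)] a finite \'etale quotient of an abelian variety, or
\item[(b)] a quotient of the bounded symmetric domain dual to $G/P'$, or
\item[(c)] up to a finite \'etale cover, one of the Kuga fibre spaces of
Example~\ref{ex:JR}; this occurs only if $G/P'$ is a projective space.
\end{enumerate}
If $G/P'$ has higher rank and $K_{M'}$ is semi-ample, then {\rm(a)} or
{\rm(b)} holds for curved geometries too.
\end{thm}

\begin{proof}
Take $M'$ and $P'$ from Theorem~\ref{t:BM}, and assume $P'\ne G$. The manifold
$M'$ is K\"ahler and dominated by $M$, so it is projective. Its canonical
bundle is nef by Mori's cone theorem. Let $\g=\bigoplus_{|i|\le k}\g'_i$ be the
grading given by $P'$, and suppose that $k\ge2$.

The submodule $\g'_k\subset\pp'_+$ defines a subbundle $F\subset\Om^1_{M'}$.
The iterated bracket maps $(\pp'_+)^{\otimes k}$ equivariantly onto $\g'_k$, so
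$F$ is also a quotient of $(\Om^1_{M'})^{\otimes k}$. On a projective manifold
with pseudo-effective canonical bundle, each torsion free quotient of a tensor
power of $\Om^1$ has pseudo-effective determinant \cite{CP}. On a compact
K\"ahler manifold, the annihilator of a subbundle of $\Om^1$ with
pseudo-effective determinant is integrable \cite{Dem}. Thus the annihilator of
$F$ is a proper integrable subbundle of $TM'$, and its preimage is a proper
integrable subbundle of $TM$.

Each root space in $\g_{-1}$ lies in $\g'_0$ or in $\g'_{-1}$. As $k\ge2$, the
preimage contains $T^{-1}M$, which is bracket generating. This contradiction
shows that $k=1$. The remaining claims follow from Theorem~\ref{t:main} in
higher rank, and from the theorem quoted in Example~\ref{ex:JR} for projective
spaces.
\end{proof}

All three cases occur, by the examples in the introduction. For two of the
three inclusions we also obtain a statement without regularity.

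\begin{cor}
Let $M$ be a compact K\"ahler manifold with an arbitrary parabolic geometry
modelled on the quadric with $G$ of type $G_2$, or on the spinor variety with
$G$ of type $B_l$, $l\ge3$. If $K_M$ is semi-ample, then $M$ is a finite
\'etale quotient of a torus.
\end{cor}

\begin{proof}
The inclusion gives $M$ a conformal or spinorial structure. By
Theorem~\ref{t:main}, it remains to exclude that $K_M$ is ample. Since $P$ is
maximal, the graded piece of $TM$ given by $\g_{-i}$ has slope $i\mu$ for a
single number $\mu$. If $K_M$ is ample, then $\mu<0$, so $T^{-1}M$ destabilizes
$TM$. This contradicts the existence of a K\"ahler--Einstein metric.
\end{proof}

Under either of the first two conditions of Theorem~\ref{t:main}, a manifold
outside the list will turn out to be fibred by quotients of tori, up to a
finite cover. So two questions have to be answered.
\begin{itemize}
\item \emph{Which families of tori carry a $G_0$--structure?}
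\item \emph{What do their translations imply for the Chern classes of $M$?}
\end{itemize}

\section{Families of tori}\label{sec:4}

Let $\M\to U$ be a proper holomorphic submersion onto a ball, whose fibres are
complex tori of dimension $g$. Assume that $\M$ is K\"ahler. After shrinking
$U$, we choose a section and use it as the origin of the fibres. Then $\M$ is
the quotient of the bundle of their Lie algebras by the group
$\Lambda=H_1(\M,\Z)$, whose elements are holomorphic sections of this bundle.

The K\"ahler class is a symplectic form on $\Lambda\otimes\R$. It does not
depend on the fibre, and on each fibre it is positive of type $(1,1)$. Choose a
real symplectic basis, so that $\Lambda$ becomes a lattice in
$\R^g\oplus\R^g$. The first half of the basis is a holomorphic frame of the
bundle of Lie algebras. In this frame, Riemann's bilinear relations give
\begin{equation}\label{family}
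\M=(U\times\C^g)/\Lambda,\qquad
(m,n)\cdot(b,z)=\bigl(b,\ z+m+\tau(b)n\bigr),\qquad \tau=\tau^t,
\end{equation}
with a holomorphic matrix $\tau$.

Fix $b\in U$. The differential of the transformation $(m,n)$ is $1+N_n$, where
\[
N_n(u,w)=\bigl(0,\ d\tau(u)\,n\bigr),\qquad u\in T_bU,\ w\in\C^g.
\]
We use the same formula for all $n\in\C^g$. The endomorphisms $N_n$ express
the Kodaira--Spencer map of the family. They satisfy $N_nN_{n'}=0$, so
$1+N_n=\exp N_n$.

Now let $\M$ carry a $G_0$--structure. It lifts to a holomorphic map
$s\colon U\times\C^g\to W$ such that
\begin{equation}\label{period}
s\bigl(b,\ z+m+\tau(b)n\bigr)=(\exp N_n)\cdot s(b,z),
\qquad (m,n)\in\Lambda.
\end{equation}

\begin{lem}\label{l:incl}
The map $s$ does not depend on $z$, and each $N_n$, $n\in\C^g$, lies in the Lie
algebra of the stabilizer of $s(b,z)$.
\end{lem}

\begin{proof}
The action of the unipotent element $\exp N_n$ on $W$ is polynomial in $n$.
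Each $z$ can be moved into a fixed compact set by a lattice vector of length
$O(1+|z|)$. By \eqref{period}, the entire function $s(b,\cdot)$ has polynomial
growth, so it is a polynomial. Both sides of \eqref{period} are therefore
polynomial in $(m,n)$. Since $\Lambda$ is Zariski dense in $\C^g\oplus\C^g$,
the identity holds for all complex $m$ and $n$. The choice $n=0$ gives the
first claim, and $m=-\tau(b)n$ gives the second.
\end{proof}

In a frame adapted to the structure, we have thus obtained an inclusion of the
abelian algebra $\{N_n\}$ into $\g_0$. We next bring in the symmetry of $\tau$.
For a covector $\xi$ at $(b,z)$, let $n(\xi)\in\C^g$ have the entries
$\xi(\partial/\partial z_i)$, and put $N_\xi=N_{n(\xi)}$. The expression
\[
\xi'\bigl(N_\xi(u,w)\bigr)=n(\xi')^t\,d\tau(u)\,n(\xi)
\]
is symmetric in $\xi$ and $\xi'$. Since $\g_0$ acts on $\g_1=V^*$ by the dual
representation, this means that
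\begin{equation}\label{closed}
[N_\xi,\xi']=[N_{\xi'},\xi].
\end{equation}
In other words, the cochain $N\colon\g_1\to\g_0$ is closed.

\begin{thm}\label{t:tori}
Let $\M\to U$ be a family of complex tori with K\"ahler total space. If $\M$
carries a $G_0$--structure of higher rank, then locally over $U$ the family is
a product $U\times A$, and the translations of $A$ preserve the structure.
\end{thm}

\begin{proof}
By \eqref{closed} and \eqref{kostant}, there is $u_0\in\g_{-1}$ such that
$N_\xi=[\xi,u_0]$ for all $\xi$. Each $N_\xi$ is nilpotent, so \eqref{trace}
gives $\langle\xi,u_0\rangle=0$ for all $\xi$. Hence $u_0=0$ and $d\tau=0$ at
$b$. As $b$ was arbitrary, $\tau$ is constant. The last claim is part of
Lemma~\ref{l:incl}.
\end{proof}

\begin{rem}
For a projective space of dimension at least two we have
$\g_0=\mathfrak{gl}(V)$, and \eqref{kostant} fails. The Kodaira--Spencer map of
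Example~\ref{ex:JR} represents a nonzero class in the cohomology which appears
there.
\end{rem}

\section{Computation of the Atiyah class}\label{sec:5}

In this section $M$ is any complex manifold with a parabolic geometry with
$k=1$. Cover $M$ by open sets with holomorphic Weyl connections $\nabla^a$. On
the overlaps they differ by one--forms $\Up_{ab}$, which form a cocycle. Let
\[
\eta=[\Up_{ab}]\in H^1(M,\Om^1_M).
\]
If $\eta=0$, there is a global holomorphic Weyl connection. By \eqref{trace},
$\eta$ is a nonzero constant multiple of the Atiyah class of $K_M$. So $\eta$
vanishes on each open set where a power of $K_M$ is trivial. On a compact
K\"ahler manifold, it vanishes if and only if the real class $c_1(M)$ does.

Let $\zeta$ be a holomorphic one--form on $M$. The local sections
$\nabla^a\zeta$ of $\Om^1_M\otimes\Om^1_M$ differ by
\begin{equation}\label{cobound}
\nabla^b\zeta-\nabla^a\zeta=-C(\Up_{ab}\otimes\zeta),
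\end{equation}
where $C$ is the $G_0$--equivariant endomorphism of $\g_1\otimes\g_1$ given by
\[
C(\xi\otimes\zeta)(u,u')=\langle[[\xi,u],\zeta],u'\rangle
=\langle[\xi,u],[\zeta,u']\rangle .
\]
As $\g_1$ is abelian, the middle expression is symmetric in $\xi$ and $\zeta$.
So $C$ vanishes on $\Lambda^2\g_1$. The last expression shows that
$C=\sum_j\ad e_j\otimes\ad e^j$ for dual bases $e_j$, $e^j$ of $\g_0$. In
particular, $C$ preserves $S^2\g_1$. Its restriction to this space is, up to a
factor, the curvature operator studied by Calabi and Vesentini \cite{CV}. We
give a short proof of the one property we need.

\begin{lem}\label{l:casimir}
The operator $C$ is invertible on $S^2\g_1$.
\end{lem}

\begin{proof}
The $\g_0$--module $\g_1$ is irreducible, and its highest weight is the highest
root $\theta$ of $\g$. An irreducible component of $S^2\g_1$ thus has highest
weight $\theta+\beta$ for a root $\beta$ of $\g_1$. Let $\rho_0$ be the half
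sum of the positive roots of $\g_0$. The Casimir operator of $\g_0$ acts by
$(\lambda,\lambda+2\rho_0)$ on the module with highest weight $\lambda$. Hence
$2C$ acts on our component by
\[
c=2(\theta,\beta)+|\beta|^2-|\theta|^2-2(\theta-\beta,\rho_0).
\]
If $\beta=\theta$, then $c=2|\theta|^2$. Otherwise $\theta-\beta$ is a nonzero
sum of simple roots of $\g_0$, and $2(\theta,\beta)$ equals $0$ or
$|\theta|^2$. In the first case $c<0$, because $|\beta|\le|\theta|$.

In the second case, $\gamma=\theta-\beta$ is a positive root of $\g_0$ with
$|\gamma|=|\beta|$, and $c=|\gamma|^2-2(\gamma,\rho_0)$. This vanishes only if
$\gamma$ is simple. But then the weight $2\theta-\gamma$ has multiplicity one
in $S^2\g_1$, and it already occurs in the component with highest weight
$2\theta$. So it is not the highest weight of a component.
\end{proof}

\begin{thm}\label{t:atiyah}
If $M$ has a holomorphic vector field $v$ and a holomorphic one--form $\zeta$
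with $\zeta(v)=1$, then $\eta=0$.
\end{thm}

\begin{proof}
By \eqref{cobound} and Lemma~\ref{l:casimir}, the cocycle
$\Up_{ab}\otimes\zeta+\zeta\otimes\Up_{ab}$ is a coboundary. Inserting $v$ into
both arguments, we see that the cocycle of functions $\Up_{ab}(v)$ is a
coboundary. Inserting $v$ into one argument, we see that
$\Up_{ab}+\Up_{ab}(v)\zeta$ is a coboundary. Hence so is $\Up_{ab}$.
\end{proof}

\section{Obstructions to fibrations}\label{sec:6}

We now combine the two computations. Infinitesimal automorphisms extend along
paths, so nothing has to be known about the singular fibres.

\begin{thm}\label{t:fibr}
Let $M$ be a compact K\"ahler manifold without rational curves, with a
$G_0$--structure of higher rank. Suppose that the complement $M^0$ of a proper
analytic subset has a proper holomorphic submersion $f\colon M^0\to B^0$, whose
fibres are finite \'etale quotients of tori of positive dimension. Then
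$c_1(M)=0$ in $H^2(M,\R)$.
\end{thm}

\begin{proof}
Let $U\subset B^0$ be a small ball. The fundamental group of $f^{-1}(U)$ is
that of a fibre. It is a crystallographic group, and its translation lattice is
its unique maximal abelian normal subgroup. The corresponding finite cover of
$f^{-1}(U)$ is a K\"ahler family of tori. By Theorem~\ref{t:tori}, it is a
product $U\times A$, and the constant vertical vector fields preserve the
structure.

Two such product descriptions, or two sheets of one of them, differ by a map
$(b,z)\mapsto(b,Lz+t(b))$. Here $L$ is a constant linear map which respects the
lattices and the K\"ahler classes of the fibres. The constant vertical fields
therefore define a nonzero local system $\V$ of infinitesimal automorphisms on
$M^0$. Its monodromy preserves a lattice and a positive definite Hermitian
form, so the monodromy group is finite.

All germs of infinitesimal automorphisms form a local system on $M$, and
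$\pi_1(M^0)\to\pi_1(M)$ is onto. Thus $\V$ extends to $M$ with the same
monodromy group. So a finite \'etale cover $M_1$ of $M$ has a holomorphic vector
field $v\ne0$.

By the theorem of Fujiki \cite{Fuj} and Lieberman \cite{Lie}, a compact
K\"ahler manifold is uniruled if it has a nonzero holomorphic vector field
annihilated by all holomorphic one--forms. As $M_1$ has no rational curves,
there is a holomorphic one--form $\zeta$ for which the constant $\zeta(v)$
equals $1$. Theorem~\ref{t:atiyah} gives $c_1(M_1)=0$, and hence $c_1(M)=0$.
\end{proof}

For flat structures, the fibration will come from the monodromy. The idea of
finding it through the fundamental group is that of \cite{JR3}, see also
\cite{BM2}. We use the following structure theorem.

\begin{thm}[Campana--Claudon--Eyssidieux \cite{CCE}]\label{t:CCE}
Let $M$ be a compact K\"ahler manifold and $\rho$ a complex linear
representation of $\pi_1(M)$. After replacing $M$ by a finite \'etale cover,
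the base of the Shafarevich map $M\dashrightarrow Sh_\rho(M)$ is bimeromorphic
to the total space of a smooth fibration in complex tori over a variety of
general type.
\end{thm}

Here the base or the tori may be points. We recall that the Shafarevich map is
an almost holomorphic fibration, and that $\rho$ has finite image on the
fundamental group of its general fibre.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose first that $M$ contains a rational curve. Since $P$ is maximal,
Theorem~\ref{t:BM} shows that the normal parabolic geometry is the flat one on
$X$, and all three conditions hold. From now on $M$ has no rational curves.
Neither do its finite \'etale covers.

There are two situations in which (3) is known.

(A) Let $c_1(M)=0$. Then $\eta=0$, so $TM$ has a holomorphic connection. On a
compact K\"ahler manifold, a bundle with a holomorphic connection has zero real
Chern classes \cite{At}. A compact K\"ahler manifold with $c_1=c_2=0$ is a
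finite \'etale quotient of a torus, by Yau's theorem \cite{Yau}.

(B) Let $M$ be of general type. Then $M$ is projective, and $K_M$ is nef and
big, hence semi-ample. The exceptional locus of the canonical morphism is
covered by rational curves \cite{Kaw}, so it is empty and $K_M$ is ample. Thus
$M$ has a K\"ahler--Einstein metric with negative constant \cite{Yau}, and the
theorem quoted in Example~\ref{ex:KO} applies.

\smallskip
(2)$\Rightarrow$(3). Let $f\colon M\to B$ be the morphism with connected fibres
defined by a power of $K_M$. If $\dim B=\dim M$, we are in situation (B).
Otherwise, let $F$ be the fibre over a smooth point of $B$ which is a regular
value. A power of $K_M$ is trivial near $F$, so $TM$ has a holomorphic
connection there. The normal bundle of $F$ is trivial. Hence the real Chern
classes of $F$ are those of $TM|_F$, and they vanish. So $F$ is a finite \'etale
quotient of a torus, and Theorem~\ref{t:fibr} puts us in situation (A).

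\smallskip
(1)$\Rightarrow$(3). Let $\rho\colon\pi_1(M)\to G\subset GL(\g)$ be the
monodromy. The hypotheses of (A) and (B) descend from finite \'etale covers, so
we replace $M$ by the cover from Theorem~\ref{t:CCE}.

Suppose that the general fibre $F$ of the Shafarevich map has positive
dimension. It is a compact submanifold with trivial normal bundle and finite
monodromy. The developing map thus gives an immersion of a finite \'etale cover
$F_1$ of $F$ into $X$, and $K_{F_1}$ is the pullback of $K_X$. Then $F_1$ is a
Fano manifold and contains rational curves, which is impossible. So the
Shafarevich map is bimeromorphic.

We obtain a smooth torus fibration $\pi\colon S\to B$ and a bimeromorphic map
$\varphi\colon S\dashrightarrow M$. After a birational base change, $B$ is a
projective manifold of general type. The fibres of a sequence of blowups with
smooth centres are connected by chains of rational curves. Applied to a
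resolution of $\varphi$, this shows that $\varphi$ is holomorphic. Applied to a
resolution of $\varphi^{-1}$, it shows that the exceptional locus $S'$ of
$\varphi$ is covered by rational curves.

None of these curves lies in a torus, so $\pi(S')$ is covered by rational
curves too. Since $B$ is not uniruled, $\pi(S')$ is a proper analytic subset of
$B$. Let $B^0$ be its complement. Then $\varphi$ identifies $\pi^{-1}(B^0)$
with the complement of a proper analytic subset of $M$. If the tori are points,
we are in situation (B). If they are not, Theorem~\ref{t:fibr} puts us in
situation (A).

\smallskip
(3)$\Rightarrow$(2) and (1). The bundle $K_M$ is torsion or ample, which gives
(2). Equip $M$ with a flat K\"ahler metric or with the Bergman metric. Both are
Einstein, and the scalars act trivially on $W$. So the bundle associated with
$W$ has zero mean curvature, and Bochner's formula shows that $s$ is parallel.
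On a quotient of a torus, $s$ is then constant in affine coordinates. On a
quotient of $\D$, the stabilizer of $s$ contains the complexified restricted
holonomy group, which is the stabilizer of the standard flat structure. The two
stabilizers are connected and have the same dimension, so they coincide. The
two parallel structures then differ by a constant element of the normalizer of
$G_0$, and $s$ is constant in flat coordinates of the standard structure.
\end{proof}

\begin{rem}
Let $M$ be projective and without rational curves. Then $K_M$ is nef, and
condition (2) is the abundance conjecture for $M$. By Theorem~\ref{t:main}, a
curved structure of higher rank on a projective manifold would therefore be a
counterexample to abundance. In particular, there is none if the Kodaira
dimension is at least $\dim M-3$, since abundance then follows from the
three--dimensional case and \cite{Lai}. We make no claim about curved
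projective connections; for threefolds, see \cite{JR1,BD}.
\end{rem}

We finish by returning to the transformations \eqref{skew}. They show that the
K\"ahler hypothesis cannot be dropped from Theorem~\ref{t:tori}.

\begin{ex}
Let $l$ be even, and let $U$ be a ball in the space of complex skew $l\times l$
matrices $Y$ on which $\operatorname{Im}Y$ is invertible. The group
$\Z^l\oplus\Z^l$ acts on $U\times\C^l$ by \eqref{skew}. The quotient is a
family of complex tori which is locally modelled on the spinor variety of
$D_{l+1}$. It is not locally a product, because its period matrix $Y$ is not
constant.

For $l=2$ the model is $\CP^3$, and $Y=\tau J$ for a fixed invertible integer
matrix $J$ and a number $\tau$. Replacing $n$ by $J^{-1}n$ turns the period
matrix into $\tau$ times the identity. This is symmetric, and we recover the
local form of Example~\ref{ex:JR}. For $l\ge4$ the model has higher rank, and
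Theorem~\ref{t:tori} shows that no fibre has a K\"ahler neighbourhood.
\end{ex}

\end{document}
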